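# Reachability from Everywhere in VASS: Structural Liveness and Confluence are EXPSPACE-Complete

Claude

*Autonomous unpublished manuscript*

**Abstract.** Decision problems for Vector Addition Systems with States (VASS) tend to fall into two groups. Coverability has doubly-exponential witnesses and is EXPSPACE-complete (Lipton, '76; Rackoff, '78), with the optimal bound due to Künnemann, Mazowiecki, Schütze, Sinclair-Banks, and Węgrzycki ('23). Reachability, liveness, and the home-space problem are Ackermann-complete. We prove that reachability moves to the first group when it is demanded of all configurations at once. Let $X$ and $H$ be sets of configurations given by quantifier-free Presburger formulas, with $X$ closed under steps. If some configuration in $X$ cannot reach $H$, then there is one of doubly-exponential norm. Deciding whether one exists is EXPSPACE-complete.

This determines the complexity of three classical problems for Petri nets: whether a net has a live marking (structural liveness), whether it has a live and bounded marking, and whether it is confluent. All three are EXPSPACE-complete. To our knowledge, no elementary upper bound was known for any of them. For dimension $d$ and unary size $n$, our algorithms use non-deterministic space $2^{O(d\log d)}\cdot\log n$, so the three problems are in NL in every fixed dimension.

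## 1 Introduction

A $d$-dimensional Vector Addition System with States ($d$-VASS) is a finite automaton whose transitions add integer vectors to $d$ counters, none of which may become negative. The model is equivalent to Petri nets and to rewriting systems on commutative words. Its two basic decision problems are *reachability*, where a target configuration must be met exactly, and *coverability*, where the target counter values may be exceeded.

Lipton [18] and Rackoff [21] proved that coverability is EXPSPACE-complete. Künnemann, Mazowiecki, Schütze, Sinclair-Banks, and Węgrzycki [12] determined its dependence on the dimension: in a $d$-VASS of unary size $n$, covering runs of length $n^{2^{O(d)}}$ suffice, and this is optimal. Reachability, in contrast, is Ackermann-complete [4, 15, 17]. So is *liveness* of a given configuration, the property that no transition can ever be disabled permanently [8].

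Some natural problems have not been placed on either side of this divide. A prominent one is *structural liveness*, which asks whether a system has any live configuration. Liveness is not monotone, so it does not suffice to try large counter values. For example, in the Petri net with one place and the transitions $1\to3$ and $2\to0$, exactly the odd markings are live.

The decidability of structural liveness was still open in 2016 [1]. Jančar and Purser [11] proved it decidable and EXPSPACE-hard, and the best upper bound we know of is Ackermannian, through [9]. Jančar, Leroux, and Valůšek [10] obtained EXPSPACE-completeness for conservative nets and left the general case open.

A system fails to be structurally live exactly when *every* configuration can reach the set of configurations in which some transition is permanently disabled. We study this kind of question in general. Call a set of configurations *inductive* if no step leaves it. The set of all configurations is an example. Let $X$ and $H$ be given by quantifier-free Presburger formulas, with $X$ inductive.

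**Result 1:** If some configuration in $X$ cannot reach $H$, then some configuration in $X$ of doubly-exponential norm cannot reach $H$ (Theorem 3.1).

This does not yet give an algorithm, since testing one candidate is an instance of reachability. However, the proof yields a criterion that needs only coverability and linear algebra.

**Result 2:** Deciding whether every configuration in $X$ can reach $H$ is EXPSPACE-complete (Corollary 4.2).

Inductiveness is essential, as a singleton $X$ would give back the reachability problem. Our bounds also apply to sets with doubly-exponential constants, and this lets us close the gap for structural liveness.

**Result 3:** A structurally live $d$-VASS of size $n$ has a live configuration of norm $n^{2^{O(d\log d)}}$, and structural liveness is EXPSPACE-complete. The same holds for the existence of a live and bounded configuration (Theorem 5.1).

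Our last application comes from rewriting. A system is *confluent* if any two runs from a common configuration can be extended to meet again. Verma, Rusinowitch, and Lugiez [25] proved that confluence of commutative rewriting systems is decidable and EXPSPACE-hard. We match their lower bound.

**Result 4:** Confluence of VASS, and of commutative rewriting systems, is EXPSPACE-complete (Theorem 5.2).

**Organisation and Overview.** Section 3 proves Result 1. A configuration that cannot reach $H$ passes this property to all its successors, so we may run the system forward until its behaviour becomes simple. An argument in the style of Rackoff leads to a configuration in which some counters are confined forever to a strongly connected graph $G$ of doubly-exponential size, while all other counters are much larger than $G$. We can also arrange that $G$ has a *tour*, a cycle through all its edges, with non-negative effect.

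The key step concerns what stays reachable after such a tour is repeated many times. Repeating a tour creates a surplus of every edge, so cycles can be subtracted from a path as well as added to it. Reachability of $H$ then depends only on whether a coset of the lattice of cycle effects meets an explicit subset $H_G$ of $H$. Bounds from integer programming give a small coset that misses $H_G$, if any coset does.

Section 4 turns this criterion into an algorithm and proves the matching hardness result. Section 5 treats liveness and confluence.

**Related Work.** Rackoff's technique has been extended to many properties witnessed by a single run; see for example [5]. The bound of [12] has been carried over to the backward algorithm [22], and coverability has been studied under other parameters [3, 20].

The closest work is that of Jančar, Leroux, and Valůšek [10]. They also replace runs by linear constraints and then bound the solutions. In conservative nets all reachability sets are finite, so one can pass to a bottom strongly connected component and use Leroux's theory of mutual reachability [13, 14]. In a general net, no such component of the configuration graph need be reachable. Our tours with non-zero effect and the set $H_G$ deal with this case.

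Jančar and Leroux [9] proved that the home-space problem for semilinear sets is Ackermann-complete. They construct a semilinear *non-reachability core*: a set that cannot reach $H$ but is reachable from every configuration that cannot reach $H$. Our witnesses play the same role, and are found without reachability queries.

Several ingredients are adapted from earlier work. Lemma 3.3 is a variant of Leroux's extraction of large counters [13, 14, 16]. Lemma 3.6 follows his use of the Steinitz lemma in [14], where the relevant cycles have effect zero. Claim 3.10 uses integer proximity in the same way as the quantifier elimination of Haase, Krishna, Madnani, Mishra, and Zetzsche [7].

## 2 Preliminaries

Vectors are written in bold, and $\mathbf v[i]$ is the $i$-th entry of $\mathbf v$. The *norm* $\|\cdot\|$ of a vector or matrix is the largest absolute value of an entry.

A *$d$-VASS* $\mathcal V=(Q,T)$ has a finite set of states $Q$ and a finite set of transitions $T\subseteq Q\times\mathbb Z^d\times Q$. Its *size* is $\|\mathcal V\|=|Q|+\sum_{(p,\mathbf a,q)\in T}\max\{1,\|\mathbf a\|\}$. We assume $\|\mathcal V\|\ge2$ and, by adding idle counters, $d\ge2$.

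A *configuration* $q(\mathbf v)$ consists of a state and a vector in $\mathbb N^d$. A transition $(p,\mathbf a,q)$ gives a *step* $p(\mathbf v)\to q(\mathbf v+\mathbf a)$ whenever both vectors are non-negative. A *run* is a sequence of steps, and $x\to^*y$ means that there is a run from $x$ to $y$. In arithmetic expressions a configuration stands for its vector, and $x+\mathbf w$ has the state of $x$. Runs are *monotone*: if $x\to^*y$ and $\mathbf w\ge\mathbf0$, then $x+\mathbf w\to^*y+\mathbf w$.

A configuration $x$ *covers* $q(\mathbf t)$ if $x\to^*q(\mathbf v)$ for some $\mathbf v\ge\mathbf t$. It is *bounded* if it reaches finitely many configurations. It is *dead* if some transition occurs in no run from $x$, and *live* if it cannot reach a dead configuration. A VASS is *confluent* if, whenever $c\to^*x$ and $c\to^*y$, some configuration is reachable from both $x$ and $y$.

A *Petri net*, or *commutative rewriting system*, is a finite set of rules $\mathbf u\to\mathbf u'$ over $\mathbb N^d$. A rule rewrites a *marking* $\mathbf v\ge\mathbf u$ to $\mathbf v-\mathbf u+\mathbf u'$. We view a net as a $d$-VASS with a main state $o$ and transitions $(o,-\mathbf u,o_t)$ and $(o_t,\mathbf u',o)$ for each rule $t$. A configuration in state $o_t$ has exactly one successor. Hence this translation preserves liveness, boundedness, and confluence.

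**Definition 2.1 (Simple and Polyhedral Sets).** Fix a modulus $M\geq1$ and integer linear forms $f_1,\dots,f_s$ on $\mathbb Z^d$, the first $d$ of which are the coordinates. The *$n$-type* of $q(\mathbf v)$ records $q$, the residue of $\mathbf v$ modulo $M$, and, for each $j$, which of the following conditions holds:
$$f_j(\mathbf v)\le-n,\qquad f_j(\mathbf v)=a\ \text{ (for a specified } -n<a<n),\qquad f_j(\mathbf v)\ge n.$$

A set of configurations is *$(s,n)$-simple* if it is a union of $n$-types, for some $M\le n$ and some $s$ forms whose coefficients have absolute value at most $n$.

A set is *$n$-polyhedral* if it is a union of *pieces* $\{q(\mathbf v): E(\mathbf v,\mathbf u)\le\mathbf h\text{ for some }\mathbf u\in\mathbb Z^d\}$, where the matrix $E$ and the vector $\mathbf h$ are integral and have norm at most $n$.

We write the $s$ conditions of a type as a system $A\mathbf z\le\mathbf b$, called the *system of the type*. Every row of $A$ is some $\pm f_j$. Since counters are non-negative, the rows $-f_1,\dots,-f_d$ all occur. Thus all solutions are non-negative, and $A\mathbf w\le\mathbf0$ implies $\mathbf w\ge\mathbf0$.

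Every $(s,n)$-simple set is $n$-polyhedral, and both properties persist when $n$ is increased. A quantifier-free Presburger formula is a Boolean combination of linear inequalities and congruences. A set given by one such formula per state, of total length $\sigma$ in binary, is $(d+\sigma,2^{O(\sigma)})$-simple: take $M$ to be the product of the moduli.

We need the coverability bound in the form that is independent of the initial configuration.

**Theorem 2.2 ([12, Theorem 3.3 and Lemma 3.5]).** *Let $\mathcal V$ be a $d$-VASS and let $n\ge\|\mathcal V\|+\|\mathbf t\|$. Every configuration that covers $q(\mathbf t)$, whatever its norm, does so by a run of length at most $n^{2^{O(d)}}$.*

Consequently, there is a threshold $n^{2^{O(d)}}$ such that lowering every larger counter to the threshold does not affect whether $q(\mathbf t)$ is covered. Rackoff's original bound would also suffice for our final estimates.

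**Lemma 2.3 (Steinitz lemma [6]).** *Vectors in $\mathbb R^d$ of norm at most $\beta$ that sum to zero can be ordered so that every partial sum has norm at most $d\beta$.*

**Lemma 2.4 (see [23, Chapters 10 and 17]).** *Let $A$ be an integer matrix with $e$ columns and $\|A\|\le\beta$, where $\beta\ge2$. Let $\mathbf b$ be an integer vector and let $P=\{\mathbf z\in\mathbb R^e:A\mathbf z\le\mathbf b\}$.*

1. *If $A$ has rank $e$, then the cone $\{\mathbf z:A\mathbf z\le\mathbf0\}$ is generated by integer vectors of norm at most $(e\beta)^e$. If $\|\mathbf b\|\le\beta$, then the same bound holds for the vertices of $P$.*
2. *If $\|\mathbf b\|\le\beta$ and $P$ has an integer point, then it has one of norm $(e\beta)^{O(e)}$.*
3. *If $P$ has an integer point, then every point of $P$ is within distance $e(e\beta)^e$ of an integer point of $P$* [2].

These bounds do not depend on the number of rows, and the last does not depend on $\mathbf b$. We also use Carathéodory's theorem: a non-negative combination of vectors in $\mathbb R^d$ is a non-negative combination of at most $d$ of them.

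## 3 Bounds on the Smallest Configuration that Cannot Reach a Set

In this section and the next, we fix a $d$-VASS $\mathcal V$, an inductive $n$-polyhedral set $X$, and an $(s,n)$-simple set $H$, where $n\ge\max\{\|\mathcal V\|,d\}$. Types refer to the forms and the modulus $M$ of $H$. Note that $s\ge d\ge2$.

**Theorem 3.1.** *If some configuration in $X$ cannot reach $H$, then some configuration in $X$ of norm at most $n^{s^{O(d)}}$ cannot reach $H$. If the first configuration is bounded, then the second can be chosen bounded.*

We call a number, vector, matrix, or configuration *small* if its norm is at most $n^{s^{O(d)}}$. The hidden constant is absolute, and we increase it only a fixed number of times. Sums and products of $s^{O(d)}$ small numbers are small.

### Components and Tours

For $0\le i\le d$, define the small numbers
$$m_i:=n^{(5d)^{2i}},\qquad N_i:=m_i^{20d}.$$
Since $1+d+20d^2\le25d^2$, we have
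$$n\,(2N_{i-1})^d\le m_i\qquad\text{for } 1\le i\le d.\tag{1}$$

For $I\subseteq\{1,\dots,d\}$, let $\mathcal V_I$ be the configuration graph obtained by ignoring the counters outside $I$. Its vertices are the pairs $q(\mathbf u)$ with $\mathbf u\in\mathbb N^I$. Each edge is labelled by the transition of $\mathcal V$ that induces it, so there may be parallel edges. The *effect* $\mathrm{eff}(\pi)\in\mathbb Z^d$ of a path is the sum of the full vectors of its labels.

Every run of $\mathcal V$ projects to a path of $\mathcal V_I$. Conversely, a path with $\ell$ edges that starts at the projection of $x$ *lifts* to a run from $x$ if the counters of $x$ outside $I$ are at least $\ell n$.

**Definition 3.2 (Component).** A *component* consists of a set $I$ and a strongly connected component $G$ of $\mathcal V_I$ such that no edge leaves $G$ and all counter values in $G$ are below $2N_{|I|-1}$. The last condition is void for $I=\emptyset$.

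A configuration is *over* $G$ if its projection belongs to $G$. We call this projection its *vertex*. A configuration over $G$ is *large* if all its counters outside $I$ are at least $N_{|I|}$.

We refer to a component by $G$, and write $m=m_{|I|}$ and $N=N_{|I|}=m^{20d}$. There are finitely many components. By (1), $G$ has at most $m$ vertices and all its counter values are below $m$. It has at most $m^2$ edges, because $|T|\le n\le m$. A run that starts over $G$ stays over $G$. Largeness is relative to $G$, so a large configuration may also be small in the sense above.

**Lemma 3.3.** *Every configuration reaches a large configuration of some component.*

*Proof.* Given $c$, choose $I$ of least cardinality $i$ such that $c$ reaches a configuration $x$ whose counters outside $I$ are all at least $2N_i$. The full set $I$ qualifies, so this choice is possible. Any path of $\mathcal V_I$ with at most $m_i$ edges from the projection of $x$ lifts to a run. At the end of this run, the counters outside $I$ are at least $2N_i-nm_i\ge N_i$.

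Suppose that the projection of $x$ reaches a vertex in which some counter $j\in I$ is at least $2N_{i-1}$. By (1), a shortest path to any such vertex has at most $m_i$ edges. As $N_i\ge2N_{i-1}$, its lift ends with all counters outside $I\setminus\{j\}$ at least $2N_{i-1}$. This contradicts the choice of $I$.

Hence the part of $\mathcal V_I$ reachable from the projection of $x$ obeys the bound of Definition 3.2, and has at most $m_i$ vertices. It contains a strongly connected component that no edge leaves. The lift of a shortest path to that component ends in a large configuration. ∎

Fix a component $G$. A *cycle* is a closed path, possibly with repeated vertices. Simple paths and simple cycles have at most $m$ edges, so their effects have norm at most $m^2$. Every path decomposes into simple cycles and a simple path with the same endpoints. Every non-negative circulation is a non-negative combination of simple cycles.

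A *tour* is a cycle that uses every edge of $G$. If $G$ has no edges, the empty cycle is a tour. By Euler's theorem, an integer circulation that is positive on every edge can be traversed as a tour from any vertex. We therefore identify tours with such circulations. Adding up one simple cycle through each edge gives a tour $\theta_0$ of length at most $m^3$.

A tour is *short* if its length is at most $m^{15d}$. A short tour lifts from every large configuration.

**Lemma 3.4.** *Let $A$ be an integer matrix with $\|A\|\le n$ such that $A\mathbf w\le\mathbf0$ implies $\mathbf w\ge\mathbf0$. If $G$ has a tour $\theta$ with $A\,\mathrm{eff}(\theta)\le\mathbf0$, then it has a short tour with this property. If $\mathrm{eff}(\theta)\ne\mathbf0$, then the short tour can be chosen with non-zero effect.*

*Proof.* For some real $\alpha_0>0$, the circulation $\theta-\alpha_0\theta_0$ is non-negative. By Carathéodory's theorem, there are $e\le d$ simple cycles $\gamma_i$ and reals $\alpha_i\ge0$ such that
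$$\mathrm{eff}(\theta)=\alpha_0\,\mathrm{eff}(\theta_0)+\sum_{i=1}^e\alpha_i\,\mathrm{eff}(\gamma_i).$$

Consider the cone of all $(\alpha_0,\dots,\alpha_e)\ge\mathbf0$ for which the right-hand side $\mathbf w$ satisfies $A\mathbf w\le\mathbf0$. Its matrix has full column rank, at most $d+1\le m^2$ columns, and norm at most $dnm^4\le m^6$. By Lemma 2.4(1), the cone has integer generators of norm at most $m^{8(d+1)}\le m^{12d}$.

Take a generator with $\alpha_0>0$. If $\mathrm{eff}(\theta)\ne\mathbf0$, add to it a generator with $\mathbf w\ne\mathbf0$. No cancellation occurs, since $\mathbf w\ge\mathbf0$ throughout the cone. The resulting circulation $\alpha_0\theta_0+\sum_i\alpha_i\gamma_i$ is a tour of length at most $2m^{12d}(m^3+dm)\le m^{15d}$. ∎

We call $G$ *repetitive* if it has a tour with non-negative effect, and *pumping* if it has a tour with non-negative and non-zero effect. In both cases the tour can be chosen short, by Lemma 3.4 with $A=-\mathrm{Id}$.

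**Lemma 3.5.** *Every configuration reaches a large configuration of some repetitive component.*

*Proof.* Let $\mathcal G(c)$ be the set of components that have a large configuration reachable from $c$. This set is finite, it is non-empty by Lemma 3.3, and it can only shrink along a run. Given $c$, choose $c'$ reachable from $c$ with $\mathcal G(c')$ minimal, and take $G\in\mathcal G(c')$. Every configuration reachable from $c'$ then reaches a large configuration of $G$.

We can thus build a run $c'\to^*x_0\to^*x_1\to^*\cdots$ in which every $x_i$ is large for $G$ and is followed by a lift of $\theta_0$. By Dickson's lemma, there are $i<j$ such that $x_i$ and $x_j$ have the same vertex and $x_i\le x_j$. The run between them projects to a tour with non-negative effect. ∎

### Reachability up to a Lattice

Let $L\subseteq\mathbb Z^d$ be the group generated by the effects of the simple cycles of $G$. It contains the effect of every cycle. For $x$ and $y$ over $G$, write $x\sim y$ if
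$$y-x-\mathrm{eff}(\pi)\in L,$$
where $\pi$ is a path from the vertex of $x$ to that of $y$. Any two such paths are closed into cycles by the same return path, so the choice of $\pi$ does not matter. It follows that $\sim$ is an equivalence relation, and that $x\to^*y$ implies $x\sim y$. The next lemma is a partial converse.

**Lemma 3.6.** *Let $\theta$ be a short tour with effect $\mathbf w\ge\mathbf0$, and let $x\sim z$ be large configurations. Then $x\to^*z+k\mathbf w$ for all but finitely many $k\in\mathbb N$.*

*Proof.* Lift a simple path from $x$ to a configuration $x'$ with the vertex of $z$. The counters of $x'$ outside $I$ are at least $N-m^2$. Write $z-x'=\mathbf g_1+\dots+\mathbf g_\ell$, where $\mathbf g_j=\pm\mathrm{eff}(\gamma_j)$ for a simple cycle $\gamma_j$. If $\ell>0$, apply Lemma 2.3 to the vectors $\mathbf g_j-(z-x')/\ell$, which have norm at most $2m^2$. This orders the summands so that
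$$\Big\|\mathbf g_1+\dots+\mathbf g_j-\tfrac j\ell(z-x')\Big\|\le2dm^2\qquad\text{for all } j.\tag{2}$$

Let $\theta_j=2\theta\pm\gamma_j$, with the sign used in $\mathbf g_j$. This circulation is positive on every edge. It is therefore a tour, with effect $2\mathbf w+\mathbf g_j$ and length at most $2m^{15d}+m$.

We execute $\theta_1,\dots,\theta_\ell$ from $x'$. After $j$ tours, the configuration is $x'+\mathbf g_1+\dots+\mathbf g_j+2j\mathbf w$. By (2) and $\mathbf w\ge\mathbf0$, its counters outside $I$ are at least
$$N-m^2-2dm^2\ \ge\ m\,(2m^{15d}+m),$$
so the next tour lifts. The run ends in $z+2\ell\mathbf w$. Further copies of $\theta$ give every $k\ge2\ell$. ∎

Call a configuration *accessible* if it is reachable from a large configuration of $G$. Accessible configurations are over $G$, and they remain accessible when counters outside $I$ are increased.

**Lemma 3.7.**

1. *$L=B\mathbb Z^r$ for a small integer $d\times r$ matrix $B$ of rank $r\le d$.*
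2. *There is a small $n'\ge N$ such that accessibility of a configuration over $G$ is unaffected by lowering every counter above $n'$ to $n'$.*

*Proof.* For the first part, take a maximal linearly independent family $\mathbf a_1,\dots,\mathbf a_r$ of effects of simple cycles. For each $i$, choose a vector in $L\cap\mathrm{span}(\mathbf a_1,\dots,\mathbf a_i)$ whose coefficient of $\mathbf a_i$ is positive and least possible. This coefficient is at most $1$. Subtract integer multiples of $\mathbf a_1,\dots,\mathbf a_{i-1}$ to bring the other coefficients into $[0,1)$. The resulting vectors form a basis of $L$ and have norm at most $dm^2$.

For the second part, reverse the edges of $G$, negate their effects, and regard the result as a VASS on the counters outside $I$. Its size is at most $2m^3$. A configuration is accessible exactly when it covers $g(N,\dots,N)$ in this VASS, for some vertex $g$. Now apply Theorem 2.2. ∎

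### Witnesses

We now isolate the part of $H$ that cannot be left behind by repeating a tour.

**Definition 3.8 (Witness).** Let $H_G$ be the set of configurations $y$ such that

- (i) $y\in H$,
- (ii) $y$ is accessible, and
- (iii) $G$ has a tour $\theta$ with $A\,\mathrm{eff}(\theta)\le\mathbf0$, where $A\mathbf z\le\mathbf b$ is the system of the $n$-type of $y$.

A *witness* is a pair $(G,x)$, where $G$ is a repetitive component, $x\in X$ is large for $G$, and no $y\in H_G$ satisfies $y\sim x$.

The $n'$-type of a configuration determines its $n$-type, whether it is over $G$, its vertex if it is, and whether it is accessible. Hence $H_G$ is a union of $n'$-types.

**Claim 3.9.** *If $c\in X$ cannot reach $H$, then there is a witness $(G,x)$ with $c\to^*x$.*

*Proof.* Lemma 3.5 gives a repetitive component $G$ and a large $x$ with $c\to^*x$. Since $X$ is inductive, $x\in X$.

Suppose that $y\in H_G$ and $y\sim x$. By (ii), there is a large $z$ with $z\to^*y$, and so $z\sim x$. By (iii) and Lemma 3.4, there is a short tour whose effect $\mathbf w$ satisfies $A\mathbf w\le\mathbf0$. In particular, $\mathbf w\ge\mathbf0$. Lemma 3.6 and monotonicity give a multiple $k$ of $M$ such that
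$$x\to^*z+k\mathbf w\to^*y+k\mathbf w.$$
The last configuration has the same $n$-type as $y$, so it lies in $H$. This contradicts the assumption on $c$. ∎

**Claim 3.10.** *If $(G,x)$ is a witness, then there is a witness $(G,x')$ with $x'$ small.*

*Proof.* Let $F$ be the matrix with rows $f_1,\dots,f_s$. Let $D$ be $M$ times the product of the absolute values of all non-zero $r\times r$ minors of $MFB$. There are at most $s^d$ such minors, so $D$ is small. If $r=0$, we read empty determinants as $1$ here and below.

Let $\beta\ge n'$ be a small number that we specify later. Choose $x'$ with the state of $x$ such that

- (a) $x'$ lies in a piece of $X$ that contains $x$,
- (b) $x'\equiv x\pmod D$, and
- (c) $x'$ and $x$ satisfy the same inequalities $\mathbf g\cdot\mathbf z\le h$ with integral $\mathbf g$ and $h$ of norm at most $\beta$.

These conditions form a system with $3d$ integer unknowns and small entries, and $x$ provides a solution. By Lemma 2.4(2), we can take $x'$ small. By (c), $x'$ is large and has the same vertex as $x$.

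Suppose that $y'\in H_G$ and $y'\sim x'$. We will construct $y\in H_G$ with $y\sim x$, which is a contradiction. Write
$$y'=x'+\mathbf a+MB\mathbf u,\qquad\mathbf u\in\mathbb Z^r.$$
Here $\mathbf a$ is the effect of a simple path between the two vertices, plus $B\mathbf u_0$ for some $\mathbf u_0\in\{0,\dots,M-1\}^r$. Thus $\mathbf a$ is small.

Let $A\mathbf z\le\mathbf b$ be the system of the $n'$-type of $y'$. Put $C=MAB$ and
$$P(\mathbf z)=\{\mathbf t\in\mathbb R^r:\ C\mathbf t\le\mathbf b-A(\mathbf z+\mathbf a)\}.$$
The matrix $A$ has rank $d$, so $C$ has rank $r$. Since $P(x')$ contains $\mathbf u$, it has a vertex. That is, there is a choice of $r$ rows, indicated by the subscript $0$, such that $C_0$ is invertible and the affine map
$$\mathbf t(\mathbf z)=C_0^{-1}\big(\mathbf b_0-A_0(\mathbf z+\mathbf a)\big)$$
satisfies $\mathbf t(x')\in P(x')$. By Lemma 2.4(3), there is a small vector $\boldsymbol\delta$ such that $\mathbf t(x')+\boldsymbol\delta$ is an integer point of $P(x')$.

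Both $\det(C_0)\,C_0^{-1}$ and $\det(C_0)\,\boldsymbol\delta$ are integral. After multiplication by $|\det C_0|$, the condition
$$\mathbf t(\mathbf z)+\boldsymbol\delta\in P(\mathbf z)$$
is therefore a system of linear inequalities in $\mathbf z$ with small integer entries. The bound on these entries does not depend on $\beta$, $x'$, or $y'$. We take $\beta$ to be at least this bound. The system holds for $x'$, so by (c) it holds for $x$.

Moreover, $\det C_0$ divides $D$. By (b), the vector $\mathbf t(x)-\mathbf t(x')=-C_0^{-1}A_0(x-x')$ is integral, and hence so is $\mathbf t(x)+\boldsymbol\delta$. Let $y$ have the state of $y'$ and the vector
$$x+\mathbf a+MB\,(\mathbf t(x)+\boldsymbol\delta).$$
Then $Ay\le\mathbf b$ and $y\equiv y'\pmod M$. So $y$ is a configuration with the $n'$-type of $y'$. It follows that $y\in H_G$ and that $y$ has the vertex of $y'$. The definition of $\mathbf a$ now gives $y\sim x$. ∎

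**Claim 3.11.** *If $(G,x)$ is a witness and $x$ is small, then $x$ reaches a small configuration that cannot reach $H$.*

*Proof.* Let $\theta$ be a short tour with effect $\mathbf w\ge\mathbf0$. Then $x\to^*x+k\mathbf w$ for every $k\in\mathbb N$. It suffices to find a small upper bound on those $k$ for which $x+k\mathbf w$ reaches $H$.

Suppose that $x+k\mathbf w\to^*y$ with $y\in H$. Then $y$ is accessible and $y\sim x$. As $(G,x)$ is a witness, condition (iii) fails for $y$. Let $A\mathbf z\le\mathbf b$ be the system of the $n$-type of $y$.

Decompose the projection of the run into a simple path $\pi$ and simple cycles. By Carathéodory's theorem, there are $e\le d$ simple cycles $\gamma_i$ such that the polyhedron
$$P=\Big\{(\kappa,\alpha_1,\dots,\alpha_e)\ge\mathbf0:\ A\Big(x+\mathrm{eff}(\pi)+\kappa\mathbf w+\sum_{i=1}^e\alpha_i\,\mathrm{eff}(\gamma_i)\Big)\le\mathbf b\Big\}$$
has a real point with $\kappa=k$.

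If $\kappa$ were unbounded on $P$, then the recession cone of $P$ would contain an integer point with $\kappa>0$. For that point, $\kappa\theta+\sum_i\alpha_i\gamma_i$ would be a tour satisfying (iii). So $\kappa$ is bounded on $P$ and attains its maximum at a vertex. The system defining $P$ has small entries, with a bound independent of $k$ and $y$. Lemma 2.4(1) gives the required bound on $k$. ∎

*Proof of Theorem 3.1.* Suppose that $c\in X$ cannot reach $H$. Claims 3.9, 3.10, and 3.11 give in turn a witness $(G,x)$ with $c\to^*x$, a witness $(G,x')$ with $x'$ small, and a small $c'$ that is reachable from $x'$ and cannot reach $H$. Since $X$ is inductive, $c'\in X$.

Now let $c$ be bounded. Then $G$ is not pumping, for otherwise a short tour with non-negative and non-zero effect could be repeated from $x$ forever.

We show that every configuration over a repetitive, non-pumping component is bounded; this applies to $c'$. By König's lemma, an unbounded configuration has an infinite run without repetitions. By Dickson's lemma, a segment of that run projects to a cycle with non-negative and non-zero effect. Adding this cycle to a tour with non-negative effect shows that the component is pumping. ∎

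## 4 Space Bounds for Reachability from an Inductive Set

We now show that the existence of a witness can be decided without storing its component. Call a predicate on tuples of $O(d)$ small numbers *easy* if it can be decided in non-deterministic space $s^{O(d)}\cdot\log n$, whichever constant is used in the definition of small. We assume that $\mathcal V$, $n$, and the forms $f_j$ are available to the algorithm.

**Theorem 4.1.** *Suppose that membership in $X$ and in $H$ is easy. Then one can decide in non-deterministic space $s^{O(d)}\cdot\log n$ whether every configuration in $X$ can reach $H$. The same holds for the question whether every bounded configuration in $X$ can reach $H$.*

**Corollary 4.2.** *Given a VASS and quantifier-free Presburger formulas for an inductive set $X$ and a set $H$, all in binary, it is EXPSPACE-complete to decide whether every configuration in $X$ can reach $H$. Hardness holds under unary encoding, with $X$ the set of all configurations and $H$ a singleton.*

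Non-deterministic space is closed under complement [24]. Easy predicates are therefore closed under Boolean operations, quantification over small tuples, and transitive closure, provided these are nested a fixed number of times. We represent a component by $I$ and one of its vertices.

**Lemma 4.3.** *The following predicates are easy.*

1. *A pair $(I,g)$ represents a component $G$, and a given vertex belongs to $G$.*
2. *A configuration is accessible.*
3. *Two configurations over $G$ satisfy $x\sim y$.*
4. *$G$ is repetitive; $G$ is pumping; a configuration satisfies condition (iii).*

*Proof.* For the first predicate, consider the vertices reachable from $g$ within the counter bound of Definition 3.2. We check that $g$ obeys the bound, that the successors of all these vertices obey it, and that each of them can reach $g$.

Accessibility is the coverability question from the proof of Lemma 3.7. By Theorem 2.2, we can guess a covering run of small length one step at a time.

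To test $x\sim y$, guess a path $\pi$ of at most $m$ edges between the two vertices. Then build $y-x-\mathrm{eff}(\pi)$ from $\mathbf0$ by repeatedly adding or subtracting the effect of a cycle of at most $m$ edges. By (2), it suffices to allow small partial sums.

Each predicate in the last item asks for a tour whose effect lies in a given cone and, for pumping, is non-zero. By Lemma 3.4, we may take the tour short. Repeating it once for each edge of $G$ preserves these properties. It also gives a cycle of small length that contains all edges of $G$, in lexicographic order, as a subsequence. We guess this cycle edge by edge. We store its length so far, its effect so far, the current vertex, and the next edge of the subsequence. ∎

*Proof of Theorem 4.1.* By Claims 3.9–3.11, some configuration in $X$ cannot reach $H$ if and only if there is a witness $(G,x)$ with $x$ small. By the proof of Theorem 3.1, there is a bounded such configuration if and only if $G$ can in addition be chosen non-pumping.

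Let $x$ be small, and suppose that some $y\in H_G$ satisfies $y\sim x$. The configurations equivalent to $x$ that have the $n'$-type of $y$ are described by the system of that type, its residue modulo $M$, and an equation $\mathbf z=x+\mathrm{eff}(\pi)+B\mathbf u$ with $\pi$ simple. This is a system with at most $3d$ integer unknowns and small entries. By Lemma 2.4(2), we may take $y$ small.

All quantifiers in the definition of a witness can thus be restricted to small tuples. The theorem follows from Lemma 4.3. ∎

*Proof of Corollary 4.2.* For an input of length $\sigma$, we can take $d,s=O(\sigma)$ and $n=2^{O(\sigma)}$. Theorem 4.1 and Savitch's theorem give membership in EXPSPACE.

For hardness, take an instance of coverability in a unary VASS [18]. By adding an initial and a final transition, we may assume that it asks whether $p(\mathbf0)$ covers $q(\mathbf0)$. Add a state $g$ with loops that increment and decrement each counter. Add transitions with effect zero from $q$ to $g$, and from $g$ to every state.

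If $p(\mathbf0)$ covers $q(\mathbf0)$, then it now reaches every configuration. Otherwise, it reaches no configuration in state $g$. After all transitions are reversed, every configuration can reach $p(\mathbf0)$ exactly when the coverability instance is positive. ∎

This reduction preserves the dimension. Hence, by [12, Theorem 4.2], the Exponential Time Hypothesis rules out $n^{2^{o(d)}}$-time algorithms for the special case in Corollary 4.2. Theorem 4.1 with $s=d$ solves that case in time $n^{2^{O(d\log d)}}$.

## 5 Structural Liveness and Confluence

In this section, $\mathcal V$ is a $d$-VASS of size $n$. The sets we need are no longer part of the input. We show that they fit Definition 2.1 with doubly-exponential constants.

### Upper Bounds for Structural Liveness

**Theorem 5.1.** *If $\mathcal V$ has a live configuration, then it has one of norm at most $n^{2^{O(d\log d)}}$. Whether it has one can be decided in non-deterministic space $2^{O(d\log d)}\cdot\log n$. Both statements also hold for live and bounded configurations. Both problems are EXPSPACE-complete for VASS and for Petri nets, under unary or binary encoding.*

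*Proof.* Let $X$ be the set of all configurations and $H$ the set of dead configurations. The live configurations are those that cannot reach $H$.

A transition $(p,\mathbf a,q)$ occurs in some run from $x$ if and only if $x$ covers $p(\mathbf a^-)$, where $\mathbf a^-[i]=\max\{0,-\mathbf a[i]\}$. By Theorem 2.2, the set $H$ is therefore $(d,n_1)$-simple, with modulus $1$, for some $n_1=n^{2^{O(d)}}$ with $n_1\ge\max\{n,d\}$. Membership in $H$ is easy, since we can guess covering runs of the length given by Theorem 2.2 and then complement.

The upper bounds follow from Theorems 3.1 and 4.1, applied with $s=d$ and with $n_1$ in place of $n$. Under binary encoding, $d$ and $\log n$ are at most linear in the input length, so the space used is exponential.

Structural liveness is EXPSPACE-hard [11], already for conservative nets [10]. All markings of a conservative net are bounded, so the second problem is EXPSPACE-hard as well. ∎

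### Upper Bounds for Confluence

**Theorem 5.2.** *Confluence of $\mathcal V$ can be decided in non-deterministic space $2^{O(d\log d)}\cdot\log n$. The problem is EXPSPACE-complete for VASS and for commutative rewriting systems, under unary or binary encoding.*

Let $\mathcal V^\pm$ be obtained from $\mathcal V$ by adding $(q,-\mathbf a,p)$ for every transition $(p,\mathbf a,q)$. Write $x\leftrightarrow^*y$ for reachability in $\mathcal V^\pm$. We first describe this relation using the components of $\mathcal V^\pm$, defined with $\max\{2n,d\}$ in place of $n$. Lemmas 3.3–3.7 apply with $s=d$, as they do not involve $X$ or $H$. Descriptions of this kind are due to Leroux [14]; we derive the form that we need.

**Lemma 5.3.** *We have $x\leftrightarrow^*y$ if and only if there is a component of $\mathcal V^\pm$ for which $x$ and $y$ are accessible and $x\sim y$.*

*Proof.* Suppose that $x\leftrightarrow^*y$. By Lemma 3.3, $x$ reaches a large configuration $z$ of some component of $\mathcal V^\pm$. Runs of $\mathcal V^\pm$ can be reversed, so $z$ reaches both $x$ and $y$. Thus both are accessible, and $x\sim z\sim y$.

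Conversely, let large configurations $z$ and $z'$ reach $x$ and $y$ respectively, and let $x\sim y$. Then $z\sim z'$. Any tour followed by its reverse is a tour with effect zero. By Lemma 3.4, applied to the rows of $\mathrm{Id}$ and $-\mathrm{Id}$, there is a short tour with effect zero. Lemma 3.6 gives $z\leftrightarrow^*z'$, and so $x\leftrightarrow^*y$. ∎

*Proof of Theorem 5.2.* Confluence is equivalent to the Church–Rosser property: whenever $x\leftrightarrow^*y$, some configuration is reachable in $\mathcal V$ from both $x$ and $y$. One direction is immediate, and the other is an induction on the length of the run in $\mathcal V^\pm$.

Consider the $2d$-VASS whose configurations are pairs $(x,y)$, and whose steps perform a step of $\mathcal V$ in one of the two entries. Its size is at most $2n^2$. Let
$$X=\{(x,y):x\leftrightarrow^*y\},\qquad H=\{(x,y):x=y\}.$$
The set $X$ is inductive, and $\mathcal V$ is confluent exactly when every pair in $X$ can reach $H$. The set $H$ is simple with $3d$ forms, namely the $2d$ coordinates and the differences $x[i]-y[i]$.

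By Lemmas 5.3 and 3.7, $X$ is a union of sets of the following form. Fix a component of $\mathcal V^\pm$, accessible configurations $x_0$ and $y_0$ of norm at most $n'$, and a simple path $\pi$ from the vertex of $x_0$ to that of $y_0$. Take all pairs $(x,y)$ that have the same vertices as $(x_0,y_0)$ and satisfy
$$x\ge x_0,\qquad y\ge y_0,\qquad y-x-\mathrm{eff}(\pi)\in B\mathbb Z^r.$$
Hence $X$ is $n_2$-polyhedral for some $n_2=n^{2^{O(d\log d)}}$. Membership in $X$ is easy by Lemmas 5.3 and 4.3. Theorem 4.1, in dimension $2d$ with $s=3d$ and with $n_2$ in place of $n$, gives the upper bound.

Hardness is due to [25]; we recall a short reduction. The word problem for commutative semigroups asks whether $\mathbf u\to^*\mathbf v$ in a commutative rewriting system whose rules are closed under reversal. It is EXPSPACE-hard [19]. Add a new letter $a$ and the rules $a\to\mathbf u$ and $a\to\mathbf v$.

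If the new system is confluent, then $\mathbf u$ and $\mathbf v$ have a common descendant, so they are equivalent in the old system. Conversely, suppose that they are equivalent. Then every descendant of a word $\mathbf z$ rewrites to the word obtained from $\mathbf z$ by replacing each $a$ with $\mathbf u$, so the new system is confluent. ∎

For fixed $d$, Theorems 5.1 and 5.2 place all three problems in NL under unary encoding, and in PSPACE under binary encoding.

## 6 Conclusion

**Summary.** We have shown that doubly-exponential bounds, familiar from coverability, also govern reachability from all configurations of an inductive set. If a counterexample exists, then one of doubly-exponential norm exists (Theorem 3.1), and the decision problem is EXPSPACE-complete (Corollary 4.2). As consequences, structural liveness, the existence of a live and bounded configuration, and confluence are EXPSPACE-complete (Theorems 5.1 and 5.2).

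**Open Problems.** Our bounds have the form $n^{2^{O(d\log d)}}$, while the optimal bound for coverability is $n^{2^{O(d)}}$ [12]. We have neither removed the factor $\log d$ nor shown it to be necessary. It enters twice: when counting the vertices of a component in (1), and through the length $m^{O(d)}$ of short tours. The thin configurations of [12] address the first source but do not appear to help with the second.

It would also be interesting to know whether quantifying over all configurations lowers the complexity of reachability in extensions of VASS, such as branching or pushdown VASS.
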